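# A Sharper Explicit Upper Bound for the Rank of $J_0(q)$

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that, for every large prime $q$,

$$\sum_{f\in S_2(q)^*}\operatorname{ord}_{s=\frac12}L(f,s)\le 1.105\,|S_2(q)^*|.$$

Kowalski and Michel obtained the constant $6.5$, and Kowalski, Michel and VanderKam lowered it to $1.1891$. The main step is the evaluation of a second moment with a mollifier of length $q^{5/9-\varepsilon}$. This step uses the recent zero-free half-plane $\operatorname{Re}s>7/8$ for Dirichlet $L$-functions.

## 1 Introduction

Let $q$ be prime, let $S_2(q)^*$ be the set of primitive forms of weight 2 and level $q$, and put $r_f=\operatorname{ord}_{s=1/2}L(f,s)$. The Jacobian $J_0(q)$ has dimension $|S_2(q)^*|$ and analytic rank $\sum_f r_f$. Kowalski and Michel [KM] proved that the ratio of rank to dimension is at most $6.5$ for large $q$. The best bound we know of in the literature is $1.1891$ [KMV]. Brumer [Br] and Murty conjectured that the ratio tends to $\frac12$. A bound slightly below $1$ is known under the Generalized Riemann Hypothesis [ILS]; see [BPZ] for the relation with Landau–Siegel zeros.

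**Theorem 1** *If the Jacobians $J_0(q)$ satisfy the Birch and Swinnerton-Dyer conjecture, then $\operatorname{rank}J_0(q)\le1.105\dim J_0(q)$ for all large primes $q$.*

This follows at once from

**Theorem 2** *For all large primes $q$ we have $\sum_{f\in S_2(q)^*}r_f\le1.105\,|S_2(q)^*|$.*

Like [KMV], we bound the frequency with which derivatives of $L(f,s)$ vanish at $\frac12$. Mollifiers of length $q^{1/2}$ show that half of the even forms have $r_f=0$ [IS], and that $\frac78$ of the odd forms have $r_f=1$ [KMV]. These proportions cannot lead to a constant below $\frac98$. We improve both.

**Theorem 3** *For all large primes $q$, at least $52.3\%$ of the even forms have $r_f=0$, and at least $89\%$ of the odd forms have $r_f=1$.*

The proof has three ingredients. Each derivative receives its own mollifier. The off-diagonal terms of the second moment are estimated by Linnik's dispersion method, in the spirit of [Dr], [ABL] and [To]; the model for lengthening a mollifier in this way is Conrey's work on $\zeta$ [Co]. Finally, much as in Harman's sieve [Ha], we remove from the Möbius function a small piece that our estimates do not reach.

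Besides published results, recalled where they are needed, we use the main theorem of the preprint [OAI]:

**(Z)** *No Dirichlet $L$-function, including $\zeta$, vanishes in $\operatorname{Re}s>7/8$.*

It enters only in Appendix C. Without it, our argument gives Theorem 2 with $1.146$. We do not reach the conjectured value $\frac12$, nor a constant below $1$. For the latter, this method would need mollifiers of length about $q^{0.7}$.

**Conventions.** We put $\theta=7/64$. We write $A\preccurlyeq B$ if $A\ll_\varepsilon q^\varepsilon B$, where $\varepsilon>0$ is arbitrarily small and may change from line to line. *Negligible* means $O(q^{-A})$ for every $A$. A function $w$ is *flat at scale $x$* if it is supported where $|t|\asymp x$ and $w^{(j)}\preccurlyeq x^{-j}$ for each $j$. Dyadic partitions are smooth.

## 2 Computation of the constant

Put $\hat q=\sqrt q/2\pi$, $\mathcal L=\log\hat q$ and $x_k=\log k/\mathcal L$. Let $\lambda_f(n)$ be the normalized Hecke eigenvalues. The function

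$$\Lambda_f(\alpha)=e^{\alpha}\,\Gamma(1+\alpha/\mathcal L)\,L(f,\tfrac12+\alpha/\mathcal L)$$

satisfies $\Lambda_f(-\alpha)=\varepsilon_f\Lambda_f(\alpha)$, where $\varepsilon_f=(-1)^{r_f}$. The symbol $\sum^h$ denotes summation with the weights $1/4\pi(f,f)$.

### 2.1 Step 1: reduction to a harmonic average

For $k\ge0$ let

$$\pi_k=\limsup_{q\to\infty}\frac{2}{|S_2(q)^*|}\#\{f: r_f>k,\ r_f\equiv k\bmod 2\}.$$

Asymptotically half of the forms are odd, and $\sum_f r_f^2\ll|S_2(q)^*|$ ([KMV], [HM]). Hence

$$\limsup_{q\to\infty}\frac1{|S_2(q)^*|}\sum_f r_f\le\frac12+\sum_{k\ge0}\pi_k.\tag{1}$$

The natural average is asymptotic to the harmonic average weighted by $L(\mathrm{sym}^2f,1)/\zeta(2)$. Let $W_z$ be the part of this Euler product with $p\le z$, and let $m_p$ be the Sato–Tate mean square of its factor at $p$. Then

$$\sum\nolimits^h\big(L(\mathrm{sym}^2f,1)/\zeta(2)-W_z\big)^2\longrightarrow\prod_p m_p-\prod_{p\le z}m_p .$$

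Indeed, the three terms of the expanded square are given by the moment formula of [CM], by Serre's equidistribution theorem [Se], and by Petersson's formula. The limit tends to $0$ as $z\to\infty$.

Approximate $W_z$ uniformly within $1/z$ by a positive polynomial $W$ in the $\lambda_f(p)$, $p\le z$, with Sato–Tate mean $1$. Write $\mathbb E(\,\cdot\,)=\sum^hW(f)(\,\cdot\,)$. From now on, $o(1)$ refers to letting $q\to\infty$ and then $z\to\infty$. Natural averages of bounded quantities differ from their $\mathbb E$-averages by $o(1)$.

Suppose that $X=\sum_j\Lambda_f^{(j)}(0)M_j(f)$, where $j\le k$, $j\equiv k\bmod 2$, and the $M_j$ are real. Then $X$ vanishes if $r_f>k$ or $r_f\not\equiv k$. Averaging $(1-X/2)^2$ over the forms with $r_f\equiv k$ gives

$$\pi_k\le1-2\,\mathbb EX+\tfrac12\,\mathbb EX^2+o(1).\tag{2}$$

### 2.2 Step 2: a substitute for the Möbius function

Fix a smooth $\psi_0$ with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For $U$ a fixed power of $q$, put $\psi(x)=\psi_0(x/U)$, $\psi^*(x)=\psi(x)/\log x$, and

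$$\mu_U(n)=\mu(n)\prod_{p\mid n}(1-\psi(p)),\qquad \varrho(n)=1_{n>1}\prod_{p\mid n}\psi(p).$$

Thus $\mu_U*1=1_{n=1}+\varrho$. For $x\le U^3$ define

$$s(x)=(\log x)\Big(\sum_p\frac{\psi(p)}p\psi^*(x/p)-\frac12\int\psi^*(t)\psi^*(x/t)\frac{dt}t\Big),\qquad \mathfrak c=\frac{2s}{1+s}.$$

We have $x^js^{(j)}\ll_j1$, and $s=0$ for $x\le U^2$. For $x\ge U^2$, Mertens' theorem gives $s(x)=\log(\log x/\log U-1)+o(1)$. On the integers up to $U^3$ we set

$$\mathfrak b=\varrho*\varrho-\mathfrak c\varrho,\qquad \kappa_U=\mu-\mu*\mathfrak b .$$

The function $\mathfrak c$ is chosen so that $\mathfrak b$ has mean zero with a power saving (see (17)). Note that $\kappa_U(n)=\mu(n)$ for $n\le U^2$, and that

$$\kappa_U=2\mu_U-\mu_U*\mu_U*1+\mu_U*\big(\mathfrak c\cdot(\mu_U*1)\big).\tag{3}$$

In the last term the first variable is below $U$, where $\mu=\mu_U$.

### 2.3 Step 3: the mollified moments

Let $P=\prod_{p\le z}p$. All sequences $Y=(Y_k)$ are supported on the squarefree $k$ coprime to $P$. Put $\Delta_0=57/56$ and $\Delta=10/9$. We call $Y$ *admissible* if, on these $k$,

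$$Y_k=F_0(x_k)+F_1(x_k)\,\mu(k)\kappa_U(k),\qquad U=q^{2/9},$$

where $F_0$ and $F_1$ are fixed smooth real functions with compact support in $[0,\Delta_0)$ and $[0,\Delta)$ respectively. The mollifier is

$$M_Y(f)=\frac{P}{\varphi(P)\mathcal L}\prod_{p\le z}L_p(f,\tfrac12)^{-1}\sum_kY_k\prod_{p\mid k}\Big(\frac2p-\frac{\lambda_f(p)}{\sqrt p}\Big).$$

We also define

$$\langle Y,Y'\rangle=\frac P{\varphi(P)\mathcal L}\sum_k\frac{Y_kY'_k}k,\qquad (V_{\alpha,\beta}Y)_k=\sum_m\frac{Y_{km}}m\prod_{p\mid m}(2-e^{-\alpha x_p}-e^{-\beta x_p}).$$

**Proposition 1** *For admissible $Y,Y'$, uniformly for $|\alpha|=1$ and $|\beta|=2$,*

$$\mathbb E\,\Lambda_f(\alpha)M_Y=e^\alpha\langle V_{\alpha,0}Y,1\rangle+o(1),$$

$$\mathbb E\,\Lambda_f(\alpha)\Lambda_f(\beta)M_YM_{Y'}=\sum_\pm\frac{e^{\pm(\alpha+\beta)}}{\pm(\alpha+\beta)}\langle V_{\pm\alpha,\pm\beta}Y,V_{\pm\alpha,\pm\beta}Y'\rangle+o(1).$$

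By Cauchy's formula these relations may be differentiated at $\alpha=\beta=0$. The proof is in Section 3.1.

### 2.4 Step 4: choosing the mollifiers

Let $\mathsf P_j$ be the Legendre polynomials, and put $I_j=(2j+1)\int_1^{1+\Delta_0}\mathsf P_j(y)^2dy$.

**Proposition 2** *For every $k$ we have $\pi_k\le\big(1+\sum_{j\le k,\ j\equiv k\,(2)}I_j\big)^{-1}$.*

For $k=0,1$ we use the longer mollifier. Put $D=1+\Delta=19/9$, $h=\Delta-\Delta_0=47/504$, and

$$m(x)=\int_{8/9}^x\frac{4\log(9v/4-1)}{1+\log(9v/4-1)}\frac{dv}v,\qquad \mathfrak m=\int_{\Delta_0}^\Delta m(x)\,dx.$$

**Proposition 3** *We have*

$$\pi_0\le\frac1D+\frac{(1+h)\mathfrak m}{D^2},\qquad \pi_1\le\frac1{D^3}+\frac{3\mathfrak m}{D^4}\Big(1+3h+h^2+\frac{h^3}{12}+3h\Delta(2+\Delta)\Big).$$

These are proved in Sections 3.2 and 3.3.

### 2.5 Step 5: numerical values

1. Numerical integration gives $\mathfrak m\approx0.0095$, and we use $\mathfrak m<0.0096$. Proposition 3 then gives $\pi_0<0.47605$ and $\pi_1<0.10956$. This proves Theorem 3.
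2. We have $1+I_0+I_2>58.27$ and $1+I_1+I_3>550$. So $\pi_2<0.01717$ and $\pi_3<0.00182$.
3. For $y\ge1$ we have $\mathsf P_{j+1}(y)\ge y\mathsf P_j(y)$. Chebyshev's inequality for increasing functions then gives $I_{j+1}\ge\frac73I_j$. Since $I_4>5846$, we get $\sum_{k\ge4}\pi_k<0.0003$.

The right side of (1) is therefore less than $1.1049$. Theorems 2 and 1 follow.

**Remark.** If $F_1=0$ and $F_0$ is supported in $[0,1)$, Proposition 1 does not need Appendices C and D. Proposition 2 with $1$ in place of $\Delta_0$ then bounds (1) by $\frac12+\frac12+\frac18+\frac2{111}+\frac1{513}+0.0004<1.146$, without (Z).

## 3 The intermediate statements

### 3.1 Proposition 1

Put $\omega=(\alpha+\beta)/2\mathcal L$ and $\nu=(\alpha-\beta)/2\mathcal L$; both have size $\asymp1/\log q$. Let

$$\tau_\nu(n)=\sum_{ad=|n|}(a/d)^\nu,\qquad \gamma(s)=\hat q^{2s}\Gamma(1+s+\nu)\Gamma(1+s-\nu),$$

$$\mathcal D_\ell(s)=\gamma(s)\zeta(1+2s)\tau_\nu(\ell)\ell^{-1/2-s}.$$

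The Hecke relations give $WM_YM_{Y'}=\sum_\ell a_\ell\lambda_f(\ell)\ell^{-1/2}$, with $a_\ell\preccurlyeq1$ and $q\nmid\ell$. The appendices prove

**Theorem 4** *There is $\delta'>0$ such that*

$$\mathbb E\,\Lambda_f(\alpha)\Lambda_f(\beta)M_YM_{Y'}=\sum_\ell\frac{a_\ell}{\sqrt\ell}\big(\mathcal D_\ell(\omega)+\mathcal D_\ell(-\omega)\big)+O(q^{-\delta'}).$$

The linear form $\lambda(\ell)\mapsto\tau_\nu(\ell)\ell^{-1/2-\omega}$ is a product of local forms. The one at $p$ is integration against

$$(1-p^{-1-2\omega})L_p(\tfrac12+\alpha/\mathcal L)L_p(\tfrac12+\beta/\mathcal L)\,d\mu_{ST}.$$

So the primes $p\le z$ contribute $(1+o(1))\varphi(P)/P$. For $p>z$, the quantity $2/p-\lambda(p)/\sqrt p$ has mean $(2-e^{-\alpha x_p}-e^{-\beta x_p})/p$ and variance $(1-p^{-1-2\omega})/p$. After centring each factor, we see that the primes $p>z$ contribute

$$\sum_k\frac1k\prod_{p\mid k}(1-p^{-1-2\omega})\,(V_{\alpha,\beta}Y)_k(V_{\alpha,\beta}Y')_k.$$

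The sequences $V_{\alpha,\beta}Y$ are bounded, since $\sum_{p\le q}x_p/p\ll1$. The product over $p\mid k$ is $1+O(1/z)$ on average. As $\gamma(\omega)\zeta(1+2\omega)\sim e^{\alpha+\beta}\mathcal L/(\alpha+\beta)$, the second formula follows.

For the first, $L(f,\frac12+\alpha/\mathcal L)$ differs negligibly from its Dirichlet series cut off smoothly at $q^{1+\varepsilon}$. In Petersson's formula the argument of $J_1$ is then $O(q^{-1/5})$. Lemma 1 below, with $\rho=a=1$ and $\sigma=q$, bounds the off-diagonal terms by a negative power of $q$. The diagonal is the linear form $\lambda(\ell)\mapsto\ell^{-1/2-\alpha/\mathcal L}$, which gives the stated main term. □

### 3.2 Proposition 2

Define $(A_jY)_k=\sum_px_p^jY_{kp}/p$. These operators commute and are bounded on sequences supported in $x_k\le\Delta$. Their adjoints are $(A_j^*Y)_k=\sum_{p\mid k}x_p^jY_{k/p}$. Since our sequences are supported on squarefree integers,

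$$V_{\alpha,\beta}=\exp\Big(-\sum_{j\ge1}\frac{(-\alpha)^j+(-\beta)^j}{j!}A_j\Big).\tag{4}$$

Consider sequences $F(x_k)$ with $F$ piecewise smooth. Up to $o(1)$, the inner product is that of $L^2(0,\infty)$, and $A_j$ acts by $F\mapsto\int_0^\infty t^{j-1}F(\cdot+t)\,dt$. So for $Y=\Phi''$, formula (4) gives $V_{\alpha,\beta}Y=(\partial-\alpha)(\partial-\beta)\Phi+o(1)$.

The first moment in Proposition 1 is therefore $E_\alpha(\Phi)=e^\alpha(\alpha\Phi(0)-\Phi'(0))$. After an integration by parts, the second moment for $Y=\Phi''$ and $Y'=\tilde\Phi''$ is

$$\int_{-1}^1e^{(\alpha+\beta)y}dy\int_0^\infty(\Phi''-\alpha^2\Phi)(\tilde\Phi''-\beta^2\tilde\Phi)\,dx+\sum_\pm E_{\pm\alpha}(\Phi)E_{\pm\beta}(\tilde\Phi).$$

In (2) take $M_j=M_{\Phi_j''}$. Put $R(x,y)=\sum_j\Phi_j(x)y^j$ and $\Psi=R_{xx}-R_{yy}$. Up to $o(1)$ we obtain

$$\mathbb EX=(R_y-R_x)(0,1)=\int_0^\infty\Psi(x,1+x)\,dx,\qquad \pi_k\le(1-\mathbb EX)^2+\frac12\int_0^\infty\!\!\int_{-1}^1\Psi^2\,dy\,dx.$$

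When $R$ is a function of $x$ times a function of $y$, these are the formulae of [KMV].

Solving for $\Phi_k,\Phi_{k-2},\dots$ in turn, we can arrange that

$$\Psi=\phi(x)\sum_{j\le k,\ j\equiv k\,(2)}(2j+1)\mathsf P_j(1+x)\mathsf P_j(y),$$

for any smooth $\phi$ with compact support in $[0,\Delta_0)$. Let $\phi$ tend to the constant $(1+\sum_j I_j)^{-1}$ on this interval. The orthogonality of the $\mathsf P_j$ gives the result. □

### 3.3 Proposition 3

Write $A=A_1$ and $B=1+A^*$, and let $v$ be the sequence $1+x_k$. For $X=\Lambda_f^{(i)}(0)M_Y$ with $i=0,1$, Proposition 1 and (4) give $\mathbb EX=\langle Y,v^i\rangle$ and $\frac12\mathbb EX^2=\langle Q_iY,Y\rangle$. Here $Q_0$ and $Q_1$ are the symmetric operators

$$Q_0=B+A,\qquad 3Q_1=B^3+3B^2A+3BA^2+A^3-\tfrac12(A_3+A_3^*).$$

We omit errors $o(1)$ throughout this section.

Let $Y^{(0)}=1$ and $Y^{(1)}=3v$, both restricted to $x_k\le\Delta$. We claim that in this range

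$$Q_iY^{(i)}=D^{2i+1}v^i.\tag{5}$$

For $i=0$ this follows from $B1=v$ and $A1=D-v$. For $i=1$ we have

$$Av=\tfrac12(D^2-v^2),\qquad A^2v=\tfrac13D^3-\tfrac12D^2v+\tfrac16v^3,\qquad A_3v=2A^3v.$$

Hence

$$3Q_1v=D^3v+B\big(B^2v-\tfrac32Bv^2+\tfrac12v^3\big)-\tfrac12A_3^*v.$$

With $s_j=\sum_{p\mid k}x_p^j$, one has

$$Bv=v^2-s_2,\qquad Bv^2=v^3-2vs_2+s_3,\qquad Bs_2=vs_2-s_3,\qquad Bs_3=vs_3-s_4=A_3^*v.$$

So the bracket equals $s_3/2$, and (5) follows.

Put $Z'_k=\mu(k)(\mu*\mathfrak b)(k)$ and $Z=Y^{(i)}Z'1_{x_k>\Delta_0}$. The sequence $Y=D^{-2i-1}(Y^{(i)}-Z)$ can be approximated in norm by admissible sequences. Since $\langle Y^{(i)},v^i\rangle=D^{2i+1}-1$, (2) and (5) give

$$\pi_i\le D^{-2i-1}+D^{-4i-2}\langle Q_iZ,Z\rangle.\tag{6}$$

Let $n$ be the product of the primes above $U$ dividing $k$. Then $Z'_k=\mu(n)\mathfrak b(n)$. We may ignore the primes in $[U,2U]$. Thus $Z'_k$ equals $\mathfrak c(n)$ if $n$ is prime, $2-\mathfrak c(n)$ if $n$ has two prime factors, and $0$ if $n=1$.

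In the variable $t=x_n$, the first two kinds of $n$ have logarithmic densities $dt/t$ and $s\,dt/t$. Also $\mathfrak c^2+s(2-\mathfrak c)^2=4s/(1+s)$. So the mean square of $Z'_k$ at $x_k=x$ is $m(x)$.

Let $F=\max Y^{(i)}$, which is $1$ or $3D$. If $x_k$ and $x_{kl}$ both lie in $(\Delta_0,\Delta]$, then $l<U$ and so $Z'_{kl}=Z'_k$. Hence $\langle A_3Z,Z\rangle\ge0$ and, since $m$ is increasing,

$$\langle A^jZ,Z\rangle\le F^2\int_{\Delta_0}^\Delta m(x)\frac{(\Delta-x)^j}{j!}dx\le\frac{F^2\mathfrak m\,h^j}{(j+1)!}.$$

This gives $\langle Q_0Z,Z\rangle\le(1+h)\mathfrak m$.

For $i=1$, the expansion of $3\langle Q_1Z,Z\rangle$ is

$$\langle(1+6A+6A^2+2A^3-A_3)Z,Z\rangle+6\|AZ\|^2+6\langle A^2Z,AZ\rangle.$$

By Cauchy's inequality, $(AZ)^2\le hA(Z^2)$, so $\|AZ\|^2\le h\Delta\|Z\|^2$. Since $A1+A^*1=\Delta$, we also have $\langle A^2Z,AZ\rangle\le\frac12\Delta\|AZ\|^2$. Inserting these bounds in (6) completes the proof. □

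## A Two summation lemmas

**Lemma 1** *Let $(\rho,\sigma)=1$, let $\chi$ be an even character modulo $f\mid\rho$, and let $a\in\{1,q\}$ be coprime to $\rho\sigma$. Let $\alpha_m$ and $\gamma_k$ be supported on $|m|\asymp M$ and on $|k|\asymp K$, $(k,a)=1$, where $\rho\sigma MK\le q^{O(1)}$. If $\phi$ is flat at a scale $x\preccurlyeq1$, then*

$$\sum_{m,k}\alpha_m\gamma_k\sum_{(c,\rho)=1}\chi(c)\frac{S(ak\bar\rho,m;\sigma c)}{\sigma c\sqrt\rho}\,\phi\Big(\frac{4\pi\sqrt{a|km|}}{\sigma c\sqrt\rho}\Big)\preccurlyeq\Big(\frac a{x^2}\Big)^\theta\Big(1+\frac{\sqrt fM}{\rho\sigma}\Big)^{\frac12}\Big(1+\frac{\sqrt fK}{\rho\sigma}\Big)^{\frac12}\|\alpha\|_2\|\gamma\|_2.$$

*Proof.* This is the method of [DI]; the versions with nebentypus are in [Dr] and [To, §2]. Apply Kuznetsov's formula for $\Gamma_0(\rho\sigma)$ at the cusps $\infty$ and $1/\sigma$, with the frequency $a|k|$ at $\infty$. The Bessel transforms are $\preccurlyeq x^{-2\theta}$, and they restrict the spectral parameters to size $\preccurlyeq1$.

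Use Hecke eigenbases, also for the Eisenstein series [Yo]. The coefficient at $a|k|$ is then $\lambda(a)$ times the coefficient at $|k|$, and $|\lambda(a)|\le2a^\theta$ [KS]. Now apply Cauchy's inequality and the spectral large sieve. At either cusp, for a sequence of length $M$, its constant is $\preccurlyeq1+\sqrt fM/\rho\sigma$. □

Put

$$\mathcal B^+=-\frac\pi{\sin\pi\nu}(J_{2\nu}-J_{-2\nu}),\qquad\mathcal B^-=4\cos(\pi\nu)K_{2\nu},\qquad\varpi_c(u)=\frac1c\sum_\pm\zeta(1\pm2\nu)\Big(\frac{|u|}{c^2}\Big)^{\pm\nu}.$$

For $(a,c)=1$ and $g$ smooth with compact support in $\mathbf R\setminus\{0\}$, Voronoi's formula reads

$$\sum_u\tau_\nu(u)e\Big(\frac{au}c\Big)g(u)=\int g\varpi_c+\frac1c\sum_{m\ne0}\tau_\nu(m)e\Big(-\frac{\bar am}c\Big)\tilde g_c(m),\tag{7}$$

where $\tilde g_c(m)=\int g(u)\mathcal B^{\operatorname{sgn}(mu)}(4\pi\sqrt{|mu|}/c)\,du$.

Given $R\ge1$, split $\tau_\nu=\tau^\flat+\tau^\sharp$, where

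$$\tau^\flat(u)=\sum_{c\le R}S(u,0;c)\varpi_c(u)=\sum_{d\mid u,\ d\le R}\ \sum_{c\le R,\ d\mid c}d\,\mu(c/d)\varpi_c(u).\tag{8}$$

The last inner sum is $\preccurlyeq1$, and so are its derivatives with respect to $\log|u|$.

**Lemma 2** *Let $g$ be supported on an interval of length $O(L)$ in $|u|\asymp V$, with $L\le V$ and $g^{(j)}\preccurlyeq L^{-j}$. If $hR\le Lq^{-\varepsilon}$, then up to a negligible error*

$$\sum_{u\equiv v\,(h)}\tau^\sharp(u)g(u)=\frac1h\sum_{c\mid h,\ c>R}S(v,0;c)\int g\varpi_c+\frac1h\sum_{c\mid h}\frac1c\sum_{m\ne0}\tau_\nu(m)S(v,m;c)\tilde g_c(m).$$

*The sum over $m$ may be restricted to $|m|\preccurlyeq c^2V/L^2$, and the second term is $\preccurlyeq(hV/L)^{1/2}$.*

*Proof.* Detect the congruence by additive characters and apply (7). By Poisson summation, $\tau^\flat$ accounts for the integrals with $c\le R$. Integration by parts truncates the sum over $m$. The last assertion follows from Weil's bound and $\tilde g_c(m)\preccurlyeq L(1+|m|V/c^2)^{-1/4}$. □

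## B Proof of Theorem 4

We reduce the moment to an additive divisor sum, as in the formula of Kuznetsov and Bykovskii [By]. In weight 2 a truncation is needed first. Fix a small $\delta>0$, restrict to $\ell\asymp X$, and put

$$H=X/q,\qquad T=(1+H)^{32/25}q^\delta.$$

The functional equation gives

$$\Lambda_f(\alpha)\Lambda_f(\beta)=\sum_{q\nmid d}\frac1d\sum_n\frac{\tau_\nu(n)\lambda_f(n)}{\sqrt n}\mathcal V(nd^2),$$

$$\mathcal V(x)=\sum_\pm\frac1{2\pi i}\int_{(3/4)}\frac{\gamma(w\pm\omega)}{x^{w\pm\omega}}\Big(1-\frac{w^2}{\omega^2}\Big)\frac{dw}w.$$

Here $x^j\mathcal V^{(j)}(x)\preccurlyeq x^{-\varepsilon}(1+x/q)^{-A}$. We apply Petersson's formula

$$\sum\nolimits^h\lambda_f(\ell)\lambda_f(n)=1_{\ell=n}-2\pi\sum_{q\mid c}\frac{S(\ell,n;c)}cJ_1\Big(\frac{4\pi\sqrt{\ell n}}c\Big).$$

Replace $J_1(y)$ by $J^*(y)=J_1(y)\psi_0(y\sqrt T)$. Lemma 1 with $\rho=a=1$ and $\sigma=q$, applied to dyadic ranges of $y$, bounds the total error by

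$$\preccurlyeq T^{\theta-1/2}(1+H)^{1/2}=q^{-25\delta/64}.$$

The terms with $q\mid d$ are negligible. So we may sum over all $d$ in the diagonal, and over all $(c,d)$ with $q\mid cd$ elsewhere.

Apply (7) to the sum over $n$. The integrals against $\varpi_c$ contribute $\preccurlyeq q^{-3/2}$ for each $\ell$, which is acceptable. In the other terms put $cd=qb$ and use $\sum_{c\mid qb}S(\ell-u,0;c)=qb\,1_{qb\mid\ell-u}$. The off-diagonal part of $\sum^h\Lambda_f(\alpha)\Lambda_f(\beta)\lambda_f(\ell)$ becomes

$$-\frac1{\sqrt\ell}\sum_{b\ge1}\ \sum_{0\ne u\equiv\ell\,(qb)}\tau_\nu(u)\int_0^\infty J^*(y)\,\mathcal B^{\operatorname{sgn}u}\big(y\sqrt{|u|/\ell}\big)\,\mathcal V\Big(\frac{(qby)^2}{16\pi^2\ell}\Big)dy.\tag{9}$$

**The terms $u=\ell$.** Restoring $J_1$ in these terms costs $\preccurlyeq(H/T)^{1/2}\le q^{-\delta/2}$ in total. The Weber–Schafheitlin integral gives, for $\operatorname{Re}s$ near $3/4$,

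$$\int_0^\infty J_1(y)\mathcal B^+(y)y^{-2s}dy=-\frac{2\cos(\pi s)\Gamma(2s)}{4^s}\prod_\pm\frac{\Gamma(1-s\pm\nu)}{\Gamma(1+s\pm\nu)}.$$

The sum over $b$ gives $\zeta(2s)$. Put $F(w)=\mathcal D_\ell(w+\omega)+\mathcal D_\ell(w-\omega)$. By the functional equation of $\zeta$, the diagonal and the terms $u=\ell$ add up to

$$\frac1{2\pi i}\int_{(3/4)}\big(F(w)+F(-w)\big)\Big(1-\frac{w^2}{\omega^2}\Big)\frac{dw}w=F(0).$$

This is the main term of Theorem 4.

**The terms $u=\ell+qn$ with $n\ne0$.** If $X<q^{1-2\delta}$ these are negligible, by the decay of $\mathcal V$. So assume $X\ge q^{1-2\delta}$, and localize to $|u|\asymp V$ and $y\asymp Z$.

If $Z\le q^\varepsilon$, the integral in (9) is $\preccurlyeq Z^2$, and it is negligible unless $Z^2V\preccurlyeq X$. If $Z>q^\varepsilon$, integration by parts shows that it is negligible unless $u>0$ and $q|n|\preccurlyeq X/Z$, and then it is $\preccurlyeq1$. In both cases, for fixed $n$, each differentiation in $\ell$ costs $\preccurlyeq1/L$, where $L=\min(X,V)$.

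Since $b\mid n$, the total weight is therefore $\preccurlyeq X/(X+V)$, and we may assume $V\preccurlyeq XT$. We separate $\ell$ from $n$ by Mellin inversion, in $\ell$ if $V\ge X$ and in $|u|$ otherwise. It remains to prove

$$S:=\sum_{0<|n|\ll N}\gamma_n\sum_\ell a_\ell\,\tau_\nu(\ell+qn)\,w(\ell+qn)\ll Nq^{1-\delta'},\qquad N=\frac{X+V}q,\tag{10}$$

where $|\gamma_n|\le1$ and $w$ is flat at scale $V$. This is trivial for $V<q^{1-\delta}$, so we assume $V\ge q^{1-\delta}$.

**The coefficients.** Expand the two mollifiers. The index of the $i$-th one factors as $k_i=de_im_i$, where $e_i$ collects the factors $2/p$ and $d$ comes from the Hecke relation. The triple $(d,e_1,e_2)$ has weight $\tau(e_1)\tau(e_2)/de_1e_2$, and these weights sum to $\preccurlyeq1$.

Since $X\ge q^{1-2\delta}$, we have $de_i<q^{2/9}$, so $\kappa_U(de_im_i)=\mu(de_i)\kappa_U(m_i)$. We may drop the condition that $m_i$ is squarefree. Indeed, this affects only multiples of $p^2$ with $p>q^{2/9}$, and these contribute $\preccurlyeq NXq^{-2/9}$ to $S$. So we may suppose that

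$$a_\ell=\sum_{\substack{\ell=b_0m_1m_2\\(m_i,P_i)=1}}\kappa_{U_1}(m_1)\kappa_{U_2}(m_2)v_1(m_1)v_2(m_2).\tag{11}$$

Here $b_0\ll1$, $P_i=Pde_i$, and $v_i$ is flat at scale $M_i$, with $M_1\ge M_2$ and $M_1M_2=X$. For some $c_0>0$ independent of $\delta$, each variable is of one of two kinds:

- *long*, with $U_i=q^{2/9}$ and $P_iM_i\ll q^{5/9-c_0}$;
- *short*, with $U_i=q^{57/224}$ and $P_iM_i\ll q^{57/112-c_0}$, so that $\kappa_{U_i}=\mu$.

Put $U=U_1$ and $R=q^{4\delta-2}VX$. In all cases $P_1P_2H\ll q^{1/9-2c_0}$. If $m_1$ is short, then $H\ll q^{1/56-2c_0}$. So for $\delta$ small, each of the following inequalities holds with a fixed power of $q$ to spare:

$$H^2\le U,\qquad H^2T\le U^2,\qquad U^3H\le q^{25/32},\qquad UR\le\sqrt V,\qquad R\le X^{1/3}.\tag{12}$$

The fourth follows from $U^2H^3T<q$, and the fifth from $R\preccurlyeq q^{4\delta}H^2T$.

Write $S=S^\flat+S^\sharp$ according to $\tau_\nu=\tau^\flat+\tau^\sharp$. The next two appendices prove (10) for each part.

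## C The sum $S^\flat$

Fix $n$. By (8), and since $X^{7/8}\le q^{35/36}$, it suffices to prove

$$\sum_{d\le R}\Big|\sum_{\ell\equiv-qn\,(d)}a_\ell\,g_d(\ell)\Big|\preccurlyeq X^{7/8}.\tag{13}$$

Here $g_d$ is supported on an interval of length $O(L)$, and $g_d^{(j)}\preccurlyeq L^{-j}$.

Substitute $\kappa_{U_i}=\mu-\mu*\mathfrak b$ in (11). If the argument of $\mathfrak b$ has a common factor with $d$, then $\ell$ and $n$ share a prime above $q^{2/9}$. Such terms contribute $\preccurlyeq Xq^{-2/9}\le X^{7/8}$.

From each Möbius variable extract its greatest common divisor with $d$. These divisors divide $n$, so there are $\preccurlyeq1$ choices for them. What remains is a reduced congruence modulo $d'=d/(d,n)$, which we detect by characters.

The Mellin transform of $g_d$ is $\preccurlyeq1/T_1$, where $T_1=X/L$, and it is negligible unless $|t|\preccurlyeq T_1$. So we must bound

$$\sum_{d'\le R}\frac1{\varphi(d')}\sum_{\chi\,(d')}\frac1{T_1}\int_{|t|\preccurlyeq T_1}|\mathcal A(\chi,t)|\,dt.\tag{14}$$

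Here $\mathcal A(\chi,t)$ is a smooth sum, of length $\ll X$, of a convolution of two copies of $\mu$ and at most two of $\mathfrak b$. It is twisted by $\chi(\ell)\ell^{-it}$, and its variables are coprime to given integers of size $q^{O(1)}$. We split all the variables dyadically and separate them by Mellin inversion.

**Non-principal characters.** Let $\beta(\chi,t)\ge\frac12$ be minimal such that $L(s,\chi)$ has no zero with $\operatorname{Re}s>\beta(\chi,t)$ and $|\operatorname{Im}s-t|\le q^\varepsilon$. Just to the right of this abscissa, $1/L$ and $L'/L$ are $\preccurlyeq1$, by the Borel–Carathéodory and three circles theorems. So a twisted flat sum of length $K$, of $\mu$ or over primes, is $\preccurlyeq K^{\beta(\chi,t)}$.

Let $\Pi$ be the measure with mass $\psi(p)$ at each prime $p$. Apart from terms supported on squares of primes,

$$\mathfrak b=(1-\mathfrak c/2)\,\Pi*\Pi-\mathfrak c\,\Pi.\tag{15}$$

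It follows that $\mathcal A(\chi,t)\preccurlyeq X^{\beta(\chi,t)}$.

Montgomery's density theorem [Mo, Theorem 12.2] states that

$$\sum_{c\le C}\ \sideset{}{^*}\sum_{\chi\,(c)}N(\sigma,T,\chi)\ll(C^2T)^{3(1-\sigma)/(2-\sigma)+\varepsilon}\qquad(\tfrac12\le\sigma\le1).\tag{16}$$

Together with (Z), it shows that the characters of conductor $\asymp C$ contribute to (14)

$$\preccurlyeq\max_{1/2\le\sigma\le7/8}X^\sigma C^{(4-5\sigma)/(2-\sigma)}\le X^{7/8}.$$

The last inequality is clear for $\sigma\ge4/5$. For $\sigma\le4/5$ we use $C\le X^{1/3}$, and the exponent of $X$ is then at most $\frac{11}3-2\sqrt2<0.84$.

**Principal characters.** By (Z), the Möbius sums are $\preccurlyeq K^{7/8}$. The same bound holds for integrals of $x^{-it}$ times a flat function against $\Pi-\Pi_0$, where $\Pi_0=\psi^*(x)\,dx$.

By the definition of $s$, we have $2\,\Pi*\Pi_0-\Pi_0*\Pi_0=2s\,dx/\log x$. Also $(1-\mathfrak c/2)\,2s=\mathfrak c$. Thus (15) equals

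$$(1-\mathfrak c/2)\,(\Pi-\Pi_0)*(\Pi-\Pi_0)-\mathfrak c\,(\Pi-\Pi_0).\tag{17}$$

So the sums of $\mathfrak b$ are also $\preccurlyeq K^{7/8}$. The coprimality conditions alter them by only $\preccurlyeq Kq^{-2/9}$. Hence $\mathcal A(\chi,t)\preccurlyeq X^{7/8}$, and (13) is proved. □

## D The sum $S^\sharp$

### D.1 Decomposition

Put $G_0=Hq^{3\delta}$, so that $G_0^2\le U$. Apply (3) to $m_1$, and also to $m_2$ if $U_2=U_1$. Let $d$ be the product of all the resulting variables that carry $\mu_U$.

Suppose first that $d\ge G_0$. List the prime factors of these variables in decreasing order, breaking ties by the variable they come from. Let $r$ be the shortest initial product that is at least $G_0$. Either $r$ is a single prime or $r<G_0^2$, so $G_0\le r\le2U$.

We separate the smooth weights by Mellin inversion. The only remaining link between $r$ and $\ell/r$ is that the last entry in $r$ precedes the first entry outside it. Fourier inversion removes this at the cost of a logarithm. We obtain *type II sums*, in which

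$$a_\ell=\sum_{lr=\ell}\alpha_l\beta_r,\qquad r\asymp G,\quad l\ll X/G,\quad G_0\le G\le2U,\quad\alpha_l,\beta_r\preccurlyeq1.$$

Suppose now that $d<G_0$. Each decomposed $m_i$ exceeds $G_0$, so it contains a variable with a smooth coefficient. Keep the longest such variable. The product of all the other variables is then $\ll D_1$, where

$$D_1=(XG_0)^{1/2}\ \text{ if }U_1=U_2,\qquad D_1=M_2G_0\ \text{ otherwise}.$$

We call these *type I sums*.

### D.2 Type I sums

Remove the coprimality condition on the smooth variable by Möbius inversion, which introduces a divisor $t$ of $P_1$ or $P_2$. Then $u=\ell+qn$ runs over the class $qn$ modulo $h$, where $t\mid h$ and $h\ll tD_1$.

In both cases $D_1\le q^{57/112}G_0$, so $tD_1HT<q^{0.9}$. This gives $hR\le Lq^{-\varepsilon}$, and Lemma 2 applies. Its first term is $\preccurlyeq L(h,n)/hR$. Summing over $h$ and $n$, we bound the type I sum by

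$$\preccurlyeq N\big(L/R+(D_1^3\,tT)^{1/2}\big).$$

We have $L/R\le q^{1-2\delta}$. If $U_1=U_2$, then $tH\ll q^{1/9}$, and the exponent of $q$ in $D_1^3tT$ is at most $\frac32+\frac{4.28}9+O(\delta)$. Otherwise $tH\ll q^{1/15}$, and the exponent is at most $\frac{171}{112}+\frac{4.28}{15}+O(\delta)$. Both are less than $2$, so (10) holds for type I sums.

### D.3 Type II sums

We apply Cauchy's inequality and extend the sum over $l$ to all of $\mathbf Z$. The square of a type II sum is $\preccurlyeq X\mathcal E/G$, where

$$\mathcal E=\sum_{r,s\asymp G}\Big|\sum_{n,n'}\gamma_n\bar\gamma_{n'}\sum_{l\in\mathbf Z}(\tau^\sharp w)(u)\overline{(\tau^\sharp w)(u')}\Big|,\qquad u=lr+qn,\quad u'=ls+qn'.$$

We shall prove that

$$\mathcal E\preccurlyeq NV+\frac{GN^2V}R+q^\theta G^2N(VG\,\Xi)^{1/2},\qquad\Xi=1+\frac N{\sqrt G}+\frac{N^2}{G^2}.\tag{18}$$

Put $k=sn-rn'$, so that $su-ru'=qk$ and $|k|\ll GN<q$. There are $\preccurlyeq GN$ quadruples $(r,s,n,n')$ with $k=0$, and they give the first term of (18). From now on $k\ne0$.

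**Reduction to progressions.** Choose a smooth $\eta$ that vanishes on $[2,\infty)$ and satisfies $\eta(x)+\eta(1/x)=1$. Then

$$\tau_\nu(u)=\sum_{a\mid u}\sum_\pm(a^2/|u|)^{\pm\nu}\eta(a^2/|u|).$$

Together with (8), this writes $\tau^\sharp(u)$ as a sum over the divisors $a\ll\sqrt V$ of $u$. The weights are $\preccurlyeq1$ and smooth in $u$.

Write $e=(a,r)$, $a=ea_1$ and $r=er_1$, so that $(a_1,r_1)=1$. The condition $a\mid u$ forces $e\mid n$. It puts $u'$ in a single class $v$ modulo $sa_1$, with

$$v\equiv qn'\pmod s,\qquad r_1v\equiv-qk/e\pmod{sa_1}.$$

By (12), Lemma 2 applies to the sum over $u'$, with $L=V$. Its first term is $\preccurlyeq V(s,n')(a_1,k)/(sa_1R)$. On summation this gives the second term of (18).

In the dual sum only the moduli with $c^2\succcurlyeq V$ matter. By (12) these have $a>R$. So the weights coming from (8) can be discarded, and what remains is smooth in $a$.

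**Factoring the Kloosterman sums.** Here we follow [To] and [BM]. Fix $r,s,e$ and $j=sa_1/c$, and put $j_1=(j,s)$. Write $s/j_1=f\sigma$ with $f\mid r_1^\infty$ and $(\sigma,r_1)=1$. Then $c=f\sigma c_1$, where $c_1$ runs over the integers coprime to $r_1$. Put

$$g=(r_1,f),\qquad\rho=r_1f^2/g,\qquad k'=-k/(eg)\in\mathbf Z.$$

The integers $\rho$ and $r_1$ have the same prime factors, and $f\mid\rho$. Twisted multiplicativity and orthogonality give

$$S(v,m;c)=S(qk'\bar\rho,m;\sigma c_1)\cdot\frac1{\varphi(f)}\sum_{\chi\,(f)}\chi^2(\sigma c_1)\,\mathfrak g_\chi(qn')\,\mathfrak g_\chi(m),$$

where $\mathfrak g_\chi(m)=\sum_{y\,(f)}\chi(y)e(my/f)$. For every $m$, the mean of $|\mathfrak g_\chi(m)|^2$ over $\chi$ is $\varphi(f)$. So by Cauchy's inequality, the average over $\chi$ will cost a factor at most $f$.

**Applying Lemma 1.** Localize to

$$c\asymp C\ll G\sqrt V/(ej),\qquad|m|\asymp M\preccurlyeq C^2/V,\qquad|k|\asymp K.$$

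The coefficient of $\tau_{\bar\nu}(m)S(v,m;c)$ is $V/(jC^2)$ times a function that is flat in $c$ and $m$, uniformly in $n$ and $n'$. We separate the variables by Mellin inversion and apply Lemma 1 with $a=q$. The argument of the test function is $4\pi\sqrt{q|km|/r}/c$. Hence $x^2\asymp qKM/GC^2$, which is $\preccurlyeq1$ because $qK\ll GV$.

Since $\rho\sigma\asymp G^2f/(ej_1g)$ and $g\le f$, the two large sieve factors satisfy

$$1+\frac{\sqrt fM}{\rho\sigma}\preccurlyeq\sqrt g,\qquad1+\frac{\sqrt fK}{eg\rho\sigma}\ll1+\frac{j_1N}{G\sqrt g}.$$

The value of $k$ determines $n'$ modulo $s/(r_1,s)$, and $(r_1,s)\le j_1g$. So each $k$ arises from $O(1+j_1gN/G)$ pairs $(n,n')$. As $g\ll G$,

$$\rho\sqrt g\,\Big(1+\frac{j_1N}{G\sqrt g}\Big)\Big(1+\frac{j_1gN}G\Big)\ll Gf^2j_1^2\,\Xi.$$

Let $\mathcal N_{r,s}$ be the number of pairs $(n,n')$ with $|k|\asymp K$. The contribution of our range is

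$$\preccurlyeq\frac V{jC}\Big(\frac{GC^2}{KM}\Big)^\theta fj_1\big(MG\,\Xi\,\mathcal N_{r,s}\big)^{1/2}\preccurlyeq\frac{(j,s)}j\,(s,r^\infty)\Big(\frac{qGN}K\Big)^\theta\big(VG\,\Xi\,\mathcal N_{r,s}\big)^{1/2}.$$

Summing over $j$ and $e$ costs $\preccurlyeq1$.

**Summing over $r$ and $s$.** We have

$$\sum_{r,s}(s,r^\infty)\preccurlyeq G^2,\qquad\sum_{r,s}(s,r^\infty)\,\mathcal N_{r,s}\preccurlyeq GNK.$$

For the first bound, fix $r$ and sum over the values $s_0\mid r^\infty$ of $(s,r^\infty)$. For the second, fix $s$, $s_0$ and $n$. Then $k$ is a non-zero multiple of $\operatorname{rad}s_0$, and it determines $rn'$. So the sum is $\preccurlyeq NK\sum_{s\asymp G}s/\operatorname{rad}s\preccurlyeq GNK$.

Cauchy's inequality now gives the third term of (18), multiplied by $(K/GN)^{1/2-\theta}\ll1$. This proves (18).

**Conclusion.** Since $V\le qN$ and $1-2\theta=25/32$, the bound (18) gives

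$$\frac{X\mathcal E}{G(qN)^2}\preccurlyeq\frac HG+q^{-4\delta}+\Big(\frac{G^3H}{q^{25/32}}\cdot\frac{H\,\Xi}N\Big)^{1/2}.$$

The first term is at most $q^{-3\delta}$. The last term increases with $G$, so we may take $G=2U$ in it. As $H\le N\preccurlyeq HT$, the inequalities (12) give

$$\frac{H\,\Xi}N\ll\frac HN+\frac H{\sqrt U}+\frac{HN}{U^2}\ll1.$$

They also show that $U^3Hq^{-25/32}$ is bounded by a negative power of $q$. Thus (10) holds for type II sums, and Theorem 4 is proved. □
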